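\documentclass[svgnames]{amsart}
\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amssymb, amsfonts, amsmath, amsthm}
\usepackage{epigraph}
\usepackage{enumitem}
\usepackage{hyperref}
\hypersetup{colorlinks,citecolor=Black,linkcolor=Black,urlcolor=Blue}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\newtheorem{questintro}[thmintro]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\HH}{\mathcal{H}}
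\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\PMod}{\operatorname{PMod}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\dist}{\mathrm{d}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\h}{\widehat}

\title[Groups quasi-isometric to braid groups]{Groups quasi-isometric to braid groups:\\ a complete classification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify, up to commensurability, the finitely generated groups which are quasi-isometric to the braid group on $n\ge 4$ strands. Virtually, they are exactly the $\Z$-central extensions of finite-index subgroups of the mapping class group of the $(n+1)$-punctured sphere whose Euler class vanishes on all tori. They form infinitely many commensurability classes, so braid groups are not quasi-isometrically rigid, but all of them are residually finite. We obtain the analogous classification, up to finite kernels, for mapping class groups of surfaces with boundary in every genus.

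The main tool is a procedure to glue quasimorphisms along the curve graph. We use it to show that a degree-two real class on a finite-index subgroup of a mapping class group is bounded as soon as it vanishes on tori.
\end{abstract}

\maketitle

\epigraph{O, what a tangled web we weave.}{Walter Scott, \textit{Marmion}}

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}
A basic problem in Gromov's programme \cite{Gro93} is to describe all finitely generated groups which are quasi-isometric to a given one. For the mapping class group $\Mod(S)$ of a surface without boundary, it was solved by Hamenst\"adt \cite{Ham} and by Behrstock, Kleiner, Minsky, and Mosher \cite{BKMM}: every such group is \emph{virtually isomorphic} to $\Mod(S)$, meaning that the two become isomorphic after passing to finite-index subgroups and dividing by finite normal subgroups.

Their theorem does not cover surfaces with boundary, and in particular braid groups, where boundary twists generate an infinite centre. If $\Sigma$ has $k$ boundary components, and $S$ is obtained by capping each with a punctured disc, then $\Mod(\Sigma)$ is quasi-isometric to $\Z^k\times\Mod(S)$. Groups quasi-isometric to $\Z^k\times G$ have been described when $G$ is a surface group \cite{Rie}, a uniform lattice in a semisimple Lie group \cite{KL}, or a hyperbolic group \cite{Mar}. In this paper we solve the problem when $G$ is a mapping class group. To the best of our knowledge, it was open for every braid group on at least four strands.

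\subsection*{Atoroidal extensions}
We call a central extension with torsion-free kernel \emph{atoroidal} if lifts of commuting elements commute. Equivalently, its Euler class pulls back to zero under every homomorphism from $\Z^2$. A surface $S=S_{g,n}$, of genus $g$ with $n$ punctures, is \emph{non-exceptional} if $3g-3+n\ge2$ and $S\neq S_{1,2},S_{2,0}$. Nothing is lost by the last two exclusions, as those mapping class groups are commensurable with $\Mod(S_{0,5})$ and $\Mod(S_{0,6})$, respectively.

\begin{thmintro}[see Theorem~\ref{thm:structure}]\label{intro:structure}
Let $S$ be non-exceptional and $k\ge1$. A finitely generated group is quasi-isometric to $\Z^k\times\Mod(S)$ if and only if it is virtually isomorphic to an atoroidal $\Z^k$-central extension of a finite-index subgroup of $\Mod(S)$.
\end{thmintro}

To tell these groups apart, let $\HH(S)$ be the direct limit, over all finite-index subgroups $\Gamma\le\Mod(S)$, of the spaces of atoroidal classes in $H^2(\Gamma;\Q)$. The extended mapping class group $\Mod^\pm(S)$ acts on $\HH(S)$ by conjugation, with finite orbits.

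\begin{thmintro}[see Theorem~\ref{thm:classification} and Proposition~\ref{prop:dimension}]\label{intro:classification}
Let $S$ be non-exceptional and $k\ge1$. The virtual isomorphism classes of finitely generated groups quasi-isometric to $\Z^k\times\Mod(S)$ are in bijection with the $\Mod^\pm(S)$-orbits of subspaces of $\HH(S)$ of dimension at most $k$. If $S$ has genus at most two, then $\HH(S)$ is infinite-dimensional.
\end{thmintro}

\subsection*{Application to braid groups}
The braid group $B_n$ is commensurable with $\Z\times\Mod(S_{0,n+1})$, so it corresponds to the zero subspace. Every group quasi-isometric to $B_3$ is commensurable with it \cite{MSW,Why}. With one more strand this fails:

\begin{corintro}[see Corollary~\ref{cor:braids}]\label{intro:braids}
Let $n\ge4$.
\begin{enumerate}[label=(\alph*)]
\item A finitely generated group is quasi-isometric to $B_n$ if and only if it is commensurable with an atoroidal $\Z$-central extension of a finite-index subgroup of $\Mod(S_{0,n+1})$.
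\item All such groups are residually finite and virtually poly-free.
\item They form infinitely many commensurability classes.
\end{enumerate}
\end{corintro}

The new groups are explicit: they are fundamental groups of circle bundles over Zariski-open subsets of products of two Fermat curves, and pull-backs of these. Rigidity also fails in every other genus:

\begin{corintro}[see Corollary~\ref{cor:boundary}]\label{intro:boundary}
Let $\Sigma$ have genus $g$, $n$ punctures, and $k\ge1$ boundary components, with $3g-3+n+k\ge2$. The finitely generated groups quasi-isometric to $\Mod(\Sigma)$ form infinitely many virtual isomorphism classes.
\end{corintro}

\subsection*{Bounding the Euler class}
The harder half of Theorem~\ref{intro:structure} is that an algebraic condition on commuting pairs suffices for a central extension to be quasi-isometric to a product. By a theorem of Gersten \cite{Ger}, this follows from:

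\begin{thmintro}[see Theorem~\ref{thm:bounded}]\label{intro:bounded}
Let $3g-3+n\ge1$ and let $\Gamma\le\Mod(S_{g,n})$ have finite index. A class in $H^2(\Gamma;\R)$ is bounded if and only if it is atoroidal.
\end{thmintro}

Since weakly bounded classes vanish on tori, they are all bounded on $\Gamma$. This is the property QITB of Frigerio and Sisto \cite{FS}. For finitely presented groups it corresponds to a conjecture of Gromov, which is false in general \cite{AM}. Moreover, bounded central extensions of hierarchically hyperbolic groups are hierarchically hyperbolic \cite{AHPZ,FFMS}, so every group from Theorem~\ref{intro:structure} is virtually isomorphic to a hierarchically hyperbolic group.

To prove Theorem~\ref{intro:bounded} we construct a quasimorphism on the extension which does not vanish on the centre. We do so one subsurface at a time, starting from annuli, and each step has two ingredients.
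\begin{enumerate}
\item Compatible quasimorphisms on the vertex stabilisers of a hyperbolic graph can be glued, provided that loops have linear fillings by finitely many orbits of loops (Theorem~\ref{thm:gluing}). Edge stabilisers are arbitrary. The idea of optimising over weighted paths is due to Neumann and Reeves \cite{NR}, who used it for hyperbolic groups. Related extension theorems for quasimorphisms appear in \cite{HO,BBF,Tao}.
\item Curve graphs have such fillings (Proposition~\ref{prop:filling}). For simply connected curve complexes this is a theorem of Webb \cite{Webb}. We include a short proof, based on the tightening procedure of Masur and Minsky \cite{MM2}, which also covers complexity two.
\end{enumerate}

\subsection*{Future directions}
We do not compute $\HH(S)$, and in high genus we only know that it contains the tautological classes.
\begin{questintro}
Is $\HH(S)$ finite-dimensional when the genus of $S$ is large?
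\end{questintro}

\subsection*{Overview of the paper}
Section~\ref{sec:background} collects the results we quote. In Section~\ref{sec:gluing} we prove the gluing theorem, and in Section~\ref{sec:filling} we check that it applies to curve graphs. The two are combined in Section~\ref{sec:bounded} to prove Theorem~\ref{intro:bounded}. In Section~\ref{sec:rigidity} we show that quasi-isometries respect the Euclidean factor, and deduce Theorem~\ref{intro:structure}. Finally, Section~\ref{sec:classes} contains Theorem~\ref{intro:classification} and the two corollaries.

\section{Background}\label{sec:background}

\subsection{Quasimorphisms and central extensions}
A map $\phi\colon H\to\R$ is a \emph{quasimorphism} if its \emph{defect} $\sup|\phi(ab)-\phi(a)-\phi(b)|$ is finite, and it is \emph{homogeneous} if $\phi(a^n)=n\phi(a)$ for all $n\in\Z$. Every quasimorphism is at bounded distance from a unique homogeneous one, its \emph{homogenisation}. Homogeneous quasimorphisms are invariant under conjugation and additive on commuting elements; see \cite{Cal}.

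\begin{lemma}\label{lem:finite_index}
Let $N$ be a finite-index normal subgroup of $H$. A homogeneous quasimorphism $\psi$ on $N$ which is invariant under conjugation by $H$ has a unique homogeneous extension to $H$.
\end{lemma}
\begin{proof}
Fix a transversal containing $1$, and set $\psi'(ns)=\psi(n)$ for $n\in N$ and $s$ in the transversal. As $nsn's'=n(sn's^{-1})ss'$, the map $\psi'$ is a quasimorphism, and we homogenise it. Uniqueness holds because every element has a power in $N$.
\end{proof}

\begin{defn}[Heights]
Let $1\to\R\to E\to\Gamma\to1$ be a central extension, and let $\R\le H\le E$. A \emph{height} on $H$ is a homogeneous quasimorphism $H\to\R$ which is the identity on $\R$.
\end{defn}

The Euler class of $E$ is bounded if and only if $E$ has a height. Indeed, the zero set of a height is a section with bounded cocycle. Conversely, if $E=\R\times\Gamma$ is twisted by a bounded cocycle, then we homogenise the first coordinate.

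\begin{lemma}\label{lem:gersten}
Let $1\to\Z^k\to E\xrightarrow{\pi}\Gamma\to1$ be a central extension, with $\Gamma$ finitely generated.
\begin{enumerate}
\item\label{item:undistorted} If $\Z^k$ is undistorted in $E$, then the extension is atoroidal.
\item\label{item:product} \textup{(Gersten \cite{Ger}.)} Suppose that the coordinates of $\phi\colon E\to\R^k$ are homogeneous quasimorphisms, and that $\phi$ is the inclusion on $\Z^k$. Then $(\phi,\pi)\colon E\to\R^k\times\Gamma$ is a quasi-isometry.
\end{enumerate}
\end{lemma}
\begin{proof}
If $[x,y]=z\in\Z^k$, then $z^{n^2}=[x^n,y^n]$ has length $O(n)$, which gives \eqref{item:undistorted}. The map in \eqref{item:product} is coarsely Lipschitz and coarsely surjective. If the images of $x$ and $y$ are close, then $\pi(x^{-1}y)$ and $\phi(x^{-1}y)$ are bounded, which leaves finitely many possibilities for $x^{-1}y$. So we have a coarse equivalence of quasigeodesic spaces, that is, a quasi-isometry.
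\end{proof}

\begin{rem}\label{rem:fdtc}
Let $\Sigma$ have $k$ boundary components, let $S$ be the capped surface, and suppose that $S$ is hyperbolic. Then $\Mod(\Sigma)$ is a $\Z^k$-central extension of a finite-index subgroup of $\Mod(S)$. The fractional Dehn twist coefficients \cite{Mal,IK} are homogeneous quasimorphisms as in Lemma~\ref{lem:gersten}.\eqref{item:product}, so $\Mod(\Sigma)$ is quasi-isometric to $\Z^k\times\Mod(S)$.
\end{rem}

\subsection{Surfaces and curves}
We refer to \cite{FM} for generalities. From now on $S=S_{g,n}$ is connected, orientable, and without boundary, of \emph{complexity} $\xi(S)=3g-3+n\ge1$. Curves are essential, simple, and considered up to isotopy, and a curve counts as disjoint from itself. The curve graph $\C(S)$ has an edge for every pair of distinct disjoint curves if $\xi(S)\ge2$, and is the Farey graph if $\xi(S)=1$. It is hyperbolic, and pseudo-Anosov elements act on it loxodromically \cite{MM1}.

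A \emph{domain} is an isotopy class of connected essential subsurfaces other than pairs of pants. We include $S$ itself, and give annuli complexity $0$. We say that $Z$ is \emph{nested} in $Y$ if it can be isotoped into $Y$; in particular, annuli around the components of $\partial Y$ are nested in $Y$. Let $\Mod(Y)\le\Mod(S)$ be the group of classes supported in $Y$. If $Y$ is not an annulus, then $\Mod(Y)$ maps onto a finite-index subgroup of the mapping class group of its interior, with kernel generated by the twists around $\partial Y$. The curve graph of the interior is denoted by $\C(Y)$.

A curve \emph{misses} $Y$ if it can be isotoped off $Y$, and \emph{cuts} $Y$ otherwise. If $x,y$ both cut $Y$, let $\dist_Y(x,y)$ be the distance between their subsurface projections.

\begin{prop}\label{prop:projections}
Let $\xi(S)\ge2$ and let $x,y$ be curves.
\begin{enumerate}
\item\label{item:lipschitz} If $x,y$ are disjoint and cut $Y$, then $\dist_Y(x,y)$ is bounded by a universal constant \cite{MM2}.
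\item\label{item:intersection} If $\dist_Y(x,y)\le M$ for every domain $Y$ cut by both, then the intersection number $i(x,y)$ is bounded in terms of $M$ and $S$ \cite{CR,Wat}.
\end{enumerate}
\end{prop}

\subsection{Coarse geometry of mapping class groups}
Fix a word metric on $G=\Mod^\pm(S)$.

\begin{thm}[{\cite{Ham,BKMM}}]\label{thm:bkmm}
Let $S$ be non-exceptional. For every $L$ there is $C$ such that each $(L,L)$-quasi-isometry of $G$ is within distance $C$ of the left multiplication by some element of $G$. Left multiplications by distinct elements are at infinite distance.
\end{thm}

Pseudo-Anosov elements are Morse \cite{Beh}. By \cite[Proposition 3.24]{DMS}, this means the following.

\begin{prop}\label{prop:morse}
Let $a\in G$ be pseudo-Anosov, and let $G_\omega$ be an asymptotic cone of $G$ based at the identity. The ultralimit $\ell_a\subset G_\omega$ of $\langle a\rangle$ is a bi-Lipschitz line, and every path in $G_\omega$ between two points of $\ell_a$ contains the arc of $\ell_a$ between them.
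\end{prop}

\section{Gluing heights along a hyperbolic graph}\label{sec:gluing}
In this Section we show how to assemble heights on vertex stabilisers into a height on the whole group. The \emph{sum} of some loops in a graph always means the sum of the associated integral $1$-chains.

\begin{defn}[Linear filling]
An action of a group on a connected simplicial graph $X$, with at least one edge, has \emph{linear filling} if there are finitely many orbits of edges, and there exist a constant $K$ and a finite union $\F$ of orbits of loops such that every loop of length $m$ is a sum of at most $Km$ loops from $\F$.
\end{defn}

This property passes to finite-index subgroups.

\begin{thm}\label{thm:gluing}
Let $\Gamma$ act with linear filling on a hyperbolic graph $X$, and let $1\to\R\to E\to\Gamma\to1$ be a central extension. Suppose that for every vertex $v$ we are given a height $\phi_v$ on its stabiliser $E_v\le E$, in such a way that:
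\begin{enumerate}[label=(\roman*)]
\item\label{item:equivariant} $\phi_{gv}(ghg^{-1})=\phi_v(h)$ for all $g\in E$ and $h\in E_v$;
\item\label{item:agree} $\phi_u=\phi_v$ on $E_u\cap E_v$ whenever $u,v$ are adjacent.
\end{enumerate}
Then $E$ has a height which restricts to $\phi_v$ on every $E_v$.
\end{thm}

\begin{proof}[Outline of the proof]
In Subsection~\ref{subsec:weights} we blow up $X$ to a graph $\h X$, whose edges carry weights recording the $\phi_v$. In Subsection~\ref{subsec:loops} we bound the weight of a loop linearly in its length. This lets us optimise weight against length in Subsection~\ref{subsec:optimise}, and hyperbolicity turns the result into a quasimorphism.
\end{proof}

\subsection{A weighted graph}\label{subsec:weights}
Let $B\subset X$ be a finite subgraph containing a translate of every edge and of every loop in $\F$. For each vertex $b$ of $B$, let $\bar b$ be a fixed representative of its orbit, and choose $t_b\in E$ with $t_b\bar b=b$. Let $D$ bound the defects of the finitely many heights $\phi_{\bar b}$.

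The graph $\h X$ has vertex set $E\times B^{(0)}$, with $E$ acting on the first coordinate. We define $p\colon\h X\to X$ by $p(e,b)=eb$. There are two types of edges, and each oriented edge $(y,y')$ has a \emph{weight} $w(y,y')$.
\begin{itemize}
\item \textbf{Horizontal edges} join $(e,b)$ to $(e,c)$ whenever $bc$ is an edge of $B$. They have weight $0$.
\item \textbf{Vertical edges} join any two distinct vertices $y=(e,b)$ and $y'=(e',b')$ with $p(y)=p(y')$. We set
$$w(y,y')=\phi_{\bar b}\left(t_b^{-1}e^{-1}e't_{b'}\right),$$
and use the same formula to define $w(y,y)=0$.
\end{itemize}
The weight is antisymmetric and $E$-invariant. If $y,y',y''$ all lie over $v$, and $h\in E_v$, then
\begin{equation}\label{eq:fibre}
|w(y,y')+w(y',y'')-w(y,y'')|\le D\qquad\text{and}\qquad w(y,hy)=\phi_v(h),
\end{equation}
where the equality uses \ref{item:equivariant}. The fibres of $p$ are complete graphs and every edge of $X$ has a horizontal lift. Hence $p$ is a quasi-isometry, and $\h X$ is hyperbolic.

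\subsection{Weights of loops}\label{subsec:loops}
The weight $w(\gamma)$ of an edge path is the sum of the weights of its edges, and $|\gamma|$ is its length.

\begin{lemma}\label{lem:squares}
There is $D'$ such that, whenever $(y,z)$ and $(y',z')$ are horizontal lifts of the same oriented edge, $|w(y,y')-w(z,z')|\le D'$.
\end{lemma}
\begin{proof}
Write $y=(e,b)$, $z=(e,c)$, $y'=(e',b')$, and $z'=(e',c')$. Then $e^{-1}e'$ maps $(b',c')$ to $(b,c)$. For each of the finitely many quadruples $(b,c,b',c')$ that occur, fix one $a\in E$ with this property. Thus $e^{-1}e'=ha$ for some $h\in E_b\cap E_c$. By \ref{item:equivariant}, $w(y,y')$ is within $D$ of $\phi_b(h)+\phi_{\bar b}(t_b^{-1}at_{b'})$, and $w(z,z')$ is within $D$ of $\phi_c(h)+\phi_{\bar c}(t_c^{-1}at_{c'})$. The first summands agree by \ref{item:agree}, and the second summands take finitely many values.
\end{proof}

\begin{lemma}\label{lem:linear}
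There is $C\ge1$ such that $|w(\gamma)|\le C|\gamma|$ for every loop $\gamma$ in $\h X$.
\end{lemma}
\begin{proof}
Choose a vertex $s(v)$ over each vertex $v$ of $X$, and set $f(y)=w(s(p(y)),y)$. For every oriented edge $\varepsilon$ of $X$ choose a horizontal lift $(y_\varepsilon,z_\varepsilon)$, compatibly with reversal, and set $\theta(\varepsilon)=f(y_\varepsilon)-f(z_\varepsilon)$. This is a $1$-cochain on $X$.

By \eqref{eq:fibre}, a vertical edge $(y,y')$ has weight within $D$ of $f(y')-f(y)$. Now let $(y,z)$ be a horizontal edge over $\varepsilon$. By \eqref{eq:fibre} and Lemma~\ref{lem:squares}, the numbers $f(y)-f(y_\varepsilon)$ and $f(z)-f(z_\varepsilon)$ differ by at most $D''=D'+2D$. In other words, $w(y,z)=0$ is within $D''$ of $\theta(\varepsilon)+f(z)-f(y)$. Summing along a loop, the terms involving $f$ cancel, and we get
$$|w(\gamma)-\theta(p\gamma)|\le D''|\gamma|.$$
Each loop in $\F$ lifts to a horizontal loop, which has weight zero. So $|\theta|\le D''M$ on $\F$, where $M$ is the maximal length of a loop in $\F$. Linear filling gives $|\theta(p\gamma)|\le D''MK|\gamma|$, and the Lemma follows.
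\end{proof}

\subsection{Efficient paths}\label{subsec:optimise}
The \emph{cost} of a path is $c(\gamma)=2C|\gamma|-w(\gamma)$. Let $\delta(y,y')$ be the infimum of the costs of all paths from $y$ to $y'$. Loops have non-negative cost by Lemma~\ref{lem:linear}, so $\delta$ is finite. It is $E$-invariant, vanishes on the diagonal, and satisfies the triangle inequality. We call a path from $y$ to $y'$ \emph{efficient} if its cost is at most $\delta(y,y')+1$.

\begin{proof}[Proof of Theorem~\ref{thm:gluing}]
Let $\sigma$ be a subpath of an efficient path, and let $\tau$ be a geodesic with the same endpoints. Then $c(\sigma)\le c(\tau)+1$, so Lemma~\ref{lem:linear} gives
$$2C|\sigma|-2C|\tau|\le w(\sigma)-w(\tau)+1\le C|\sigma|+C|\tau|+1.$$
Hence $|\sigma|\le3|\tau|+1$, and efficient paths are uniform quasigeodesics. As $\h X$ is hyperbolic, there is $r$ such that any three vertices $y_0,y_1,y_2$ have a centre $m$ which is within distance $r$ of every efficient path between two of them. A detour to $m$ and back along the same geodesic has weight zero, and so costs at most $4Cr$. Therefore, for $i\neq j$,
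$$\delta(y_i,y_j)\le\delta(y_i,m)+\delta(m,y_j)\le\delta(y_i,y_j)+4Cr+1.$$
Now set
$$\Phi(y,y')=\tfrac12\left(\delta(y',y)-\delta(y,y')\right).$$
By the above, $\Phi(y_i,y_j)$ is uniformly close to $\Phi(m,y_j)-\Phi(m,y_i)$. Thus
$$|\Phi(y_0,y_1)+\Phi(y_1,y_2)-\Phi(y_0,y_2)|$$
is uniformly bounded. It follows that $g\mapsto\Phi(y,gy)$ is a quasimorphism on $E$, and that its homogenisation $\phi$ does not depend on $y$.

If $(y,y')$ is an edge of weight $w$, then $\delta(y,y')\le2C-w$ and $\delta(y',y)\le2C+w$, and the sum of the two left-hand sides is non-negative. Hence $|\Phi(y,y')-w|\le2C$. Choosing $y$ over $v$, \eqref{eq:fibre} now gives $|\Phi(y,hy)-\phi_v(h)|\le2C$ for all $h\in E_v$. So $\phi$ restricts to $\phi_v$, and in particular it is a height.
\end{proof}

\section{Filling loops of curves}\label{sec:filling}
Here we check that Theorem~\ref{thm:gluing} applies to curve graphs (compare \cite{Webb}).

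\begin{prop}\label{prop:filling}
If $\xi(S)\ge1$, the action of $\Mod(S)$ on $\C(S)$ has linear filling.
\end{prop}

A loop of length $m$ in the Farey graph is a sum of at most $m$ triangles, so we assume that $\xi(S)\ge2$. We regard a loop as a cyclic sequence of curves in which consecutive terms are disjoint, and possibly equal. In a hyperbolic graph, a loop of length $m$ is a sum of $O(m)$ loops of bounded length \cite[Section III.H.2]{BH}. Hence it suffices to prove the following.

\begin{lemma}\label{lem:bounded_length}
For every $L$ there are a finite union $\F_L$ of orbits of loops and a constant $K_L$ such that each loop of length at most $L$ is a sum of at most $K_L$ loops from $\F_L$.
\end{lemma}

Given two multicurves $\sigma,\tau$ such that every component of $\sigma$ intersects every component of $\tau$, let $F(\sigma,\tau)$ be the connected subsurface they fill. We view its boundary $\partial F(\sigma,\tau)$ as a multicurve. A curve which is disjoint from $\sigma$ and $\tau$ misses $F(\sigma,\tau)$, and if such a curve exists then the boundary is non-empty.

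\begin{proof}
There are finitely many orbits of loops of length at most three. Consider a loop $(a,b,c,d)$. If $a$ and $c$ are disjoint, it is a sum of two loops of length three. Otherwise any component of $\partial F(a,c)$ is disjoint from all four curves, and the loop is a sum of four loops of length three.

Now let $L\ge5$, and assume the Lemma for $L-1$. Call a loop $(x_i)_{i\in\Z/L}$ \emph{easy} if it is a sum of at most three shorter loops. If it is not easy, then:
\begin{enumerate}[label=(E\arabic*)]
\item\label{E1} $x_{i-1}$ intersects $x_{i+1}$ for all $i$;
\item\label{E2} no curve is disjoint from $x_i$ and $x_j$, if both arcs of $\Z/L$ between $i$ and $j$ have length at least three;
\item\label{E3} no curve is disjoint from $x_{i-2}$, $x_i$, and $x_{i+1}$, and the same holds for the reversed loop.
\end{enumerate}
For example, a curve as in \ref{E3} would cut the loop into three, of lengths $4$, $3$, and $L-1$.

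\par\medskip
\textbf{Tightening.} Given any loop $(x_i)$, we consider cyclic sequences of multicurves $(\sigma_i)$, starting with $\sigma_i=\{x_i\}$. For $i=1,\ldots,L$ in turn, we replace $\sigma_i$ with $\partial F(\sigma_{i-1},\sigma_{i+1})$. At each stage, a \emph{transversal} is a loop obtained by choosing one component of every $\sigma_i$.

Changing one vertex alters a loop by a loop of length four, so every transversal differs from the original loop by at most $2L$ such loops. If some transversal, at some stage, is easy, then we are done by induction. We therefore assume that none is. By \ref{E1}, the procedure is then well-defined. Say that the sequence is \emph{tight at $i$} if $\sigma_i=\partial F(\sigma_{i-1},\sigma_{i+1})$.

\begin{claim}\label{claim:tight}
Replacing $\sigma_i$ preserves tightness at $i-1$ and at $i+1$.
\end{claim}
\begin{proof}[Proof of Claim~\ref{claim:tight}]
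We follow \cite[Lemma 4.5]{MM2}. By symmetry we only consider $i-1$. Let $V=F(\sigma_{i-1},\sigma_{i+1})$ and $\sigma_i'=\partial V$. Set $W=F(\sigma_{i-2},\sigma_i)$ and $W'=F(\sigma_{i-2},\sigma_i')$, and suppose that $\sigma_{i-1}=\partial W$. Each component of $\sigma_i'$ is disjoint from $\partial W$, and it intersects $\sigma_{i-2}$ by \ref{E1}. So it lies in $W$, and $W'\subseteq W$.

If $W'\neq W$, then some component $\beta$ of $\partial W'$ is non-peripheral in $W$. This curve is disjoint from $\sigma_{i-2}$ and $\sigma_i'$, so by \ref{E3} it intersects $\sigma_{i+1}$. Being disjoint from $\partial V$, it must lie in $V$, and therefore it is disjoint from $\sigma_i$. This is impossible, as $\sigma_{i-2}$ and $\sigma_i$ fill $W$.
\end{proof}

\textbf{Tight loops.} By the Claim, the final sequence is tight at every index. Let $Y\neq S$ be a domain, and let $I$ be the set of all $i$ such that every component of $\sigma_i$ misses $Y$. By tightness, if $i-1$ and $i+1$ belong to $I$ then so does $i$.

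It follows that the complement of $I$ is connected in $\Z/L$. Otherwise there would be $i,j\in I$ such that both arcs between them contain an index outside $I$. Both arcs would then have length at least three, and a component of $\partial Y$ would violate \ref{E2}.

Hence any two curves in $\bigcup\sigma_i$ which cut $Y$ are joined by a path of length at most $L$, all of whose vertices cut $Y$. This is also true for $Y=S$. By Proposition~\ref{prop:projections}, all intersection numbers between the curves of a transversal are bounded in terms of $L$ and $S$. There are finitely many orbits of such loops, and we add them to $\F_{L-1}$ to get $\F_L$.
\end{proof}

\section{Heights from atoroidality}\label{sec:bounded}
We can now prove Theorem~\ref{intro:bounded}, which we restate.

\begin{thm}\label{thm:bounded}
Let $\xi(S)\ge1$, let $\Gamma\le\Mod(S)$ have finite index, and let $1\to\R\to E\to\Gamma\to1$ be a central extension. Then $E$ has a height if and only if the extension is atoroidal.
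\end{thm}

If $\phi$ is a height and $[x,y]=z\in\R$, then $nz=\phi([x^n,y])$ is bounded in $n$, so $z=0$. For the rest of this Section we assume that the extension is atoroidal, and we construct a height.

\begin{notation}
For a domain $Y$, let $E_Y\le E$ be the preimage of $\Gamma\cap\Mod(Y)$. Atoroidality is only used through the following consequence: \emph{$E_Y$ commutes with every element of $E$ whose image is supported in the complement of $Y$.}
\end{notation}

\begin{defn}[Coherent family]
A \emph{coherent family of depth $d$} consists of a height $\phi_Y$ on $E_Y$ for every domain $Y$ of complexity at most $d$, such that:
\begin{enumerate}[label=(C\arabic*)]
\item\label{C1} $\phi_{gY}(ghg^{-1})=\phi_Y(h)$ for all $g\in E$ and $h\in E_Y$;
\item\label{C2} $\phi_Y$ restricts to $\phi_Z$ whenever $Z$ is nested in $Y$.
\end{enumerate}
\end{defn}

As $E_S=E$, our goal is a coherent family of depth $\xi(S)$. First we show that \ref{C1} can always be arranged by averaging.

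\begin{lemma}\label{lem:average}
Fix a coherent family of depth $d-1$, which is empty if $d=0$. Suppose that, for every $Y$ of complexity $d$, some height on $E_Y$ extends $\phi_Z$ for all $Z$ properly nested in $Y$. Then the family extends to one of depth $d$.
\end{lemma}
\begin{proof}
The heights as in the statement form a convex set, on which the stabiliser $N\le E$ of $Y$ acts by conjugation. The subgroup $E_Y$ acts trivially by conjugation invariance. The elements supported in the complement of $Y$ act trivially by atoroidality. Together they generate a finite-index subgroup of $N$, so all orbits are finite, and the average of an orbit is an $N$-invariant height. We do this for one $Y$ in each $E$-orbit, and define the other heights by \ref{C1}.
\end{proof}

If $Y$ is an annulus then $E_Y\cong\R\times\Z$ has a height. So a coherent family of depth $0$ exists. Next, we combine heights on disjoint domains.

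\begin{lemma}\label{lem:sum}
Fix a coherent family of depth $d\ge0$, and let $Z_1,\ldots,Z_r$ be pairwise disjoint domains of complexity at most $d$. Then
$$h_1\cdots h_r\mapsto\phi_{Z_1}(h_1)+\dots+\phi_{Z_r}(h_r),\qquad h_i\in E_{Z_i},$$
is a well-defined height on the subgroup $E_{Z_1}\cdots E_{Z_r}$.
\end{lemma}
\begin{proof}
The subgroups $E_{Z_i}$ commute with each other, so multiplication is a homomorphism $\prod E_{Z_i}\to E$ with central kernel. The formula defines a homogeneous quasimorphism $\psi$ on $\prod E_{Z_i}$, and we must check that $\psi$ vanishes on the kernel.

Suppose that $h_1\cdots h_r=1$. If $Z_i$ is not an annulus, then $h_i$ fixes every curve in $\C(Z_i)$, because the other factors do. So, after replacing all $h_i$ by a common power, the image of each $h_i$ is a product of powers of twists around $\partial Z_i$, and we can assume that each of these powers lies in $\Gamma$.

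Let $A_1,\ldots,A_s$ be the distinct annuli around all these boundary curves. The $E_{A_j}$ generate an abelian group $\mathcal A$, and $\mathcal A/\R$ is the direct sum of the cyclic groups $E_{A_j}/\R$. Hence there is a homomorphism $l\colon\mathcal A\to\R$ extending every $\phi_{A_j}$. By \ref{C2} and additivity on commuting elements, $\phi_{Z_i}(h_i)=l(h_i)$. Therefore $\psi(h_1,\ldots,h_r)=l(1)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bounded}]
Fix a coherent family of depth $d-1\ge0$ and a domain $Y$ of complexity $d$. By Lemma~\ref{lem:average} and induction, it suffices to find a height on $E_Y$ which extends all $\phi_Z$ for $Z$ properly nested in $Y$. We get it from Theorem~\ref{thm:gluing}, applied to the action of $\Gamma\cap\Mod(Y)$ on $\C(Y)$. This action has linear filling by Proposition~\ref{prop:filling}.

\par\medskip
\textbf{Heights on stabilisers.} Let $\sigma$ be a non-empty multicurve of $Y$, with stabiliser $E_{Y,\sigma}\le E_Y$. Let $\ZZ(\sigma)$ consist of the components of $Y-\sigma$ which are not pairs of pants, and of the annuli around the components of $\sigma\cup\partial Y$. These domains are pairwise disjoint and have complexity less than $d$. The product $H_\sigma$ of the subgroups $E_Z$, for $Z\in\ZZ(\sigma)$, is a finite-index normal subgroup of $E_{Y,\sigma}$. Lemma~\ref{lem:sum} gives a height on $H_\sigma$, which is invariant under $E_{Y,\sigma}$ by \ref{C1}. By Lemma~\ref{lem:finite_index} it extends uniquely to a height $\phi_\sigma$ on $E_{Y,\sigma}$.

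By \ref{C1} and uniqueness, the heights $\phi_v$, for $v$ a vertex of $\C(Y)$, satisfy condition~\ref{item:equivariant} of Theorem~\ref{thm:gluing}.

\par\medskip
\textbf{Agreement along edges.} Let $u,v$ be adjacent in $\C(Y)$. If $d\ge2$, let $\sigma=\{u,v\}$. Every $Z\in\ZZ(\sigma)$ is nested in a member of $\ZZ(u)$ and in a member of $\ZZ(v)$, so $\phi_u$ and $\phi_v$ both restrict to $\phi_Z$ by \ref{C2}. By additivity they agree on $H_\sigma$. Every element fixing $u$ and $v$ has a power in $H_\sigma$, so by homogeneity they agree on $E_{Y,u}\cap E_{Y,v}$.

If $d=1$, then $u$ and $v$ fill $Y$. An element fixing both has a power in the subgroup generated by $\R$ and the $E_A$, for $A$ an annulus around a component of $\partial Y$. These annuli belong to both $\ZZ(u)$ and $\ZZ(v)$, and we conclude in the same way. This proves condition~\ref{item:agree}.

\par\medskip
Theorem~\ref{thm:gluing} now gives a height on $E_Y$ extending every $\phi_v$. Each domain $Z$ properly nested in $Y$ is nested in a member of $\ZZ(v)$ for some $v$, so this height extends $\phi_Z$, as required.
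\end{proof}

\section{Central extensions from quasi-isometries}\label{sec:rigidity}
Throughout this Section $S$ is non-exceptional, $k\ge1$, and $G=\Mod^\pm(S)$. Let $\pr\colon\R^k\times G\to G$ be the projection.

\subsection{Quasi-isometries preserve the fibres}
Following Kapovich, Kleiner, and Leeb \cite{KKL}, we detect the Euclidean factor through the topology of asymptotic cones. We start with maps which move the $G$-coordinate by a finite amount, and show that this amount is uniform.

\begin{lemma}\label{lem:displacement}
For every $L$ there is $C$ such that the following holds. If $f$ is an $(L,L)$-quasi-isometry of $\R^k\times G$ and $D(f)=\sup_x\dist(\pr x,\pr f(x))$ is finite, then $D(f)\le C$.
\end{lemma}
\begin{proof}
Suppose instead that there are such maps $f_n$ with $D_n=D(f_n)\to\infty$. After conjugating by a left translation, and composing with a translation of $\R^k$, we can assume that $f_n(0,1)=(0,g_n)$ with $D_n/2\le|g_n|\le D_n$. Rescale by $D_n$ and take an ultralimit. We get a bi-Lipschitz map $f_\omega$ from $\R^k\times G_\omega$ to itself which moves the $G_\omega$-coordinate of every point by at most $1$. Moreover, if $o\in G_\omega$ is the basepoint, then $y=\pr f_\omega(0,o)$ is different from $o$.

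Let $a,b$ be independent pseudo-Anosov elements. Their orbits in $\C(S)$ are quasigeodesics with four distinct endpoints, so they diverge linearly, and $\ell_a\cap\ell_b=\{o\}$. Hence one of the two lines, call it $\ell$, does not contain $y$. Take a geodesic $\gamma$ from $y$ to $\ell$, which meets $\ell$ only at its endpoint $s$. Let $\ell_+$ and $\ell_-$ be the components of $\ell-\{s\}$.

\begin{claim}\label{claim:three}
The sets $\ell_+$, $\ell_-$, and $\{y\}$ lie in three distinct components of $G_\omega-\{s\}$.
\end{claim}
\begin{proof}[Proof of Claim~\ref{claim:three}]
As $G_\omega$ is geodesic, these components are path-connected. Proposition~\ref{prop:morse} separates $\ell_+$ from $\ell_-$. Suppose that a path $\eta$ avoiding $s$ joins $y$ to some $u\in\ell_\pm$. By the same Proposition, $\gamma\cup\eta$ contains the arc of $\ell$ from $s$ to $u$. But points of $\ell_\pm$ close enough to $s$ lie neither on $\gamma$ nor on the compact set $\eta$.
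\end{proof}

If $u\in\ell_\pm$ is at distance greater than $1$ from $s$, then $\pr f_\omega(0,u)$ lies in the same component of $G_\omega-\{s\}$ as $u$. So $\pr f_\omega(\R^k\times\ell)$ meets all three components. It follows that the closed set
$$A=\{x\in\R^k\times\ell\mid\pr f_\omega(x)=s\}$$
separates $\R^k\times\ell\cong\R^{k+1}$ into at least three components.

On the other hand, $f_\omega$ is a homeomorphism from $A$ onto a closed subset of $\R^k\times\{s\}$. We use Alexander--Spanier cohomology with compact supports and rational coefficients. The restriction $H^k_c(\R^k)\to H^k_c(A)$ is onto, as open subsets of $\R^k$ have no cohomology in degree $k+1$. Hence $\dim H^k_c(A)\le1$. The exact sequence
$$H^k_c(A)\to H^{k+1}_c(\R^{k+1}-A)\to H^{k+1}_c(\R^{k+1})=\Q$$
then shows that $\R^{k+1}-A$ has at most two components, a contradiction.
\end{proof}

\begin{cor}\label{cor:descend}
For every $L$ there is $C$ such that, for each $(L,L)$-quasi-isometry $q$ of $\R^k\times G$, there is an element $\rho(q)\in G$ with
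$$\dist\left(\pr q(x),\rho(q)\pr x\right)\le C\quad\text{for all }x.$$
No other element of $G$ makes the left-hand side bounded.
\end{cor}
\begin{proof}
Let $\ov q$ be a quasi-inverse, and let $\tau_v$ be the translation by $v\in\R^k$. The map $q\tau_v\ov q$ is at finite distance from the identity, and its quasi-isometry constants do not depend on $v$. Applying Lemma~\ref{lem:displacement} at the point $q(0,g)$, we see that $\pr q(v,g)$ is uniformly close to $\pr q(0,g)$. The same holds for $\ov q$. Thus $g\mapsto\pr q(0,g)$ and $g\mapsto\pr\ov q(0,g)$ are uniformly coarsely Lipschitz and coarsely inverse to each other, and we conclude by Theorem~\ref{thm:bkmm}.
\end{proof}

\subsection{Recovering the centre}
\begin{thm}\label{thm:structure}
A finitely generated group $\Lambda$ is quasi-isometric to $\Z^k\times\Mod(S)$ if and only if it has a finite-index subgroup $\Lambda_0$, with a finite normal subgroup $T$, such that $\Lambda_0/T$ is an atoroidal $\Z^k$-central extension of a finite-index subgroup $\Gamma\le\Mod(S)$.
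\end{thm}
\begin{proof}
Let $E$ be such an extension. Each coordinate $\Z^k\to\R$ induces an atoroidal $\R$-central extension of $\Gamma$, which has a height by Theorem~\ref{thm:bounded}. Pulling these heights back to $E$, Lemma~\ref{lem:gersten}.\eqref{item:product} shows that $E$ is quasi-isometric to $\R^k\times\Gamma$. This proves one direction.

Conversely, let $Q\colon\Lambda\to\R^k\times G$ be a quasi-isometry with $\pr Q(1)=1$, and let $\ov Q$ be a quasi-inverse. The maps $q_\lambda=Q\lambda\ov Q$ are uniform quasi-isometries. By the uniqueness in Corollary~\ref{cor:descend}, $\rho(\lambda)=\rho(q_\lambda)$ defines a homomorphism $\Lambda\to G$. Furthermore, $\pr Q(\lambda)$ is uniformly close to $\pr q_\lambda(Q(1))$, and so to $\rho(\lambda)$. After a bounded perturbation, we can therefore assume that $Q=(u,\rho)$ for some map $u\colon\Lambda\to\R^k$. In particular $\rho(\Lambda)$ has finite index.

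\par\medskip
\textbf{The kernel.} Let $N=\ker\rho$, with the metric induced from $\Lambda$. Then $u$ restricts to a quasi-isometric embedding $N\to\R^k$. This is coarsely surjective: if $Q(\lambda)$ is close to $(t,1)$, then $\rho(\lambda)$ lies in a fixed finite set, so $\lambda$ is uniformly close to $N$. By the Milnor--\v{S}varc Lemma, $N$ is finitely generated, undistorted, and quasi-isometric to $\R^k$. Hence it is virtually $\Z^k$ (see e.g. \cite{DK}). Let $A\cong\Z^k$ be a characteristic finite-index subgroup of $N$, which is then normal and undistorted in $\Lambda$.

\par\medskip
\textbf{The action on the kernel.} Fix a norm on $A$, and $C$ such that $\|a\|\le C|a|_\Lambda$ for all $a\in A$. For every $\lambda\in\Lambda$,
$$\|\lambda a\lambda^{-1}\|=\lim_{n\to\infty}\frac{\|\lambda a^n\lambda^{-1}\|}{n}\le C|a|_\Lambda.$$
So every element of $A$ has finitely many conjugates, and the centraliser of $A$ has finite index. Let $\Lambda_0$ be its intersection with $\rho^{-1}(\Mod(S))$.

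The group $N_0=N\cap\Lambda_0$ contains $A$ as a central subgroup of finite index. By Schur's theorem, its torsion elements form a finite characteristic subgroup $T$, and $N_0/T\cong\Z^k$. As $\Lambda_0$ centralises a finite-index subgroup of $N_0/T$, it centralises all of it. Thus $\Lambda_0/T$ is a $\Z^k$-central extension of $\rho(\Lambda_0)$. Its kernel is undistorted, so it is atoroidal by Lemma~\ref{lem:gersten}.\eqref{item:undistorted}.
\end{proof}

\section{Application to commensurability classes}\label{sec:classes}
In this final Section we decide which of the above extensions are virtually isomorphic, and we show that there are many of them. We keep the assumption that $S$ is non-exceptional, and write $G=\Mod^\pm(S)$.

\subsection{The invariant}
By transfer, restriction to a finite-index subgroup is injective in rational cohomology. So the atoroidal classes in $H^2(\Gamma;\Q)$ embed in $\HH(S)$, for every finite-index $\Gamma\le\Mod(S)$. Such classes are fixed by $\Gamma$, so every finite-dimensional subspace of $\HH(S)$ has a finite $G$-orbit.

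Let $E$ be an atoroidal $\Z^k$-central extension of $\Gamma$. Its Euler class gives a linear map $\operatorname{Hom}(\Z^k,\Q)\to\HH(S)$, whose image we denote by $V(E)$. This subspace does not change if we replace $E$ by a finite-index subgroup.

\begin{thm}\label{thm:classification}
Every subspace of $\HH(S)$ of dimension at most $k$ is of the form $V(E)$. Two atoroidal $\Z^k$-central extensions $E,E'$ are virtually isomorphic if and only if $V(E')=gV(E)$ for some $g\in G$.
\end{thm}
\begin{proof}
Given a subspace, choose $k$ classes which span it, all defined on the same $\Gamma$. As $\Gamma$ is finitely presented, we can clear denominators and lift them to integral classes. These define the required extension, which is atoroidal because $\Z^k$ is torsion-free.

Suppose that $V(E')=gV(E)$. After composing the projection of $E$ with conjugation by $g$, and passing to finite-index subgroups, we can assume that $E,E'$ are extensions of the same $\Gamma$ and that $V(E)=V(E')$. Their Euler classes in $H^2(\Gamma;\Q^k)$ then differ by an element of $GL_k(\Q)$. So $E$ and $E'$ embed in the same $\Q^k$-central extension of $\Gamma$, each surjecting onto $\Gamma$ and meeting $\Q^k$ in a lattice. Each of the finitely many generators of $E'$ is an element of $E$ times an element of $\Q^k$. Hence $\langle E,E'\rangle=EA$ for some finitely generated $A\le\Q^k$, and $E$ has finite index in $\langle E,E'\rangle$. By symmetry so does $E'$, and the two groups are commensurable.

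Conversely, suppose that $E$ and $E'$ are virtually isomorphic. Both are virtually torsion-free, so after passing to finite-index subgroups there is an isomorphism $E\to E'$. By the last assertion of Theorem~\ref{thm:bkmm}, finite-index subgroups of $G$ have trivial centre. So the isomorphism matches the kernels of the two extensions, and induces an isomorphism $\vartheta\colon\Gamma\to\Gamma'$. By Theorem~\ref{thm:bkmm}, $\vartheta$ is at bounded distance from the left multiplication by some $g\in G$. For every $\gamma\in\Gamma$, the left multiplications by $\vartheta(\gamma)g$ and $g\gamma$ are then at bounded distance, so $\vartheta(\gamma)=g\gamma g^{-1}$. Therefore $V(E')=gV(E)$.
\end{proof}

Together with Theorem~\ref{thm:structure}, this gives the bijection in Theorem~\ref{intro:classification}.

\subsection{Atoroidal classes from Fermat curves}
\begin{prop}\label{prop:dimension}
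If $S$ has genus at most two, then $\HH(S)$ is infinite-dimensional. If $S$ has genus at least three and at least one puncture, then $\dim\HH(S)\ge2$.
\end{prop}
\begin{proof}
\textbf{The five-punctured sphere.} Let $U=\mathbb P^1(\mathbb C)-\{0,1,\infty\}$, and let $M$ be the complement of the diagonal in $U\times U$. Then $M$ is aspherical, and its fundamental group is the pure mapping class group $\PMod(S_{0,5})$. The two projections induce forgetful maps onto $\pi_1(U)=\PMod(S_{0,4})$. Each of these sends every Dehn twist to a trivial or peripheral element.

For $m\ge4$, the Fermat curve $C$ of degree $m$ has genus $(m-1)(m-2)/2$. It is a Galois cover of $\mathbb P^1(\mathbb C)$ of degree $m^2$, branched over $\{0,1,\infty\}$, with $3m$ points over the branch set. Let $M_m\subset C\times C$ be the preimage of $M$. It is a connected finite cover of $M$, so $\Gamma_m=\pi_1(M_m)$ has finite index in $\Mod(S_{0,5})$.

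The complement $\Delta$ of $M_m$ consists of $6m$ horizontal or vertical curves and of the graphs of the $m^2$ deck transformations. By duality $H^2(C\times C,M_m;\Q)\cong H_2(\Delta;\Q)$, which has dimension $m^2+6m$. Therefore the image of
$$H^2(C\times C;\Q)\to H^2(M_m;\Q)=H^2(\Gamma_m;\Q)$$
has dimension at least $(m-1)^2(m-2)^2+2-m^2-6m$, which tends to infinity.

We now check that all classes in this image are atoroidal. Let $j\colon\Gamma_m\to\pi_1(C\times C)$ be induced by inclusion. If a power of a Dehn twist lies in $\Gamma_m$, then $j$ kills it, because in each coordinate it maps to a power of a loop around a point of $C$. Next, a subgroup $P\cong\Z^2$ of $\Gamma_m$ virtually fixes a curve $c$. The stabiliser of $c$ is virtually free modulo the twist around $c$, so $P$ contains a non-trivial power of this twist. As $\pi_1(C\times C)$ is torsion-free, $j(P)$ is cyclic. Thus every composition $\Z^2\to\Gamma_m\to\pi_1(C\times C)$ has cyclic image. Since $C\times C$ is aspherical, our classes vanish on all tori.

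\par\medskip
\textbf{Genus at most two.} Forgetting punctures, and using that $\Mod(S_{1,2})$ and $\Mod(S_{2,0})$ are commensurable with $\Mod(S_{0,5})$ and $\Mod(S_{0,6})$, we find a finite-index subgroup of $\Mod(S)$ which surjects onto a finite-index subgroup $R\le\Mod(S_{0,5})$. By the Birman exact sequence, the kernel $K$ is finitely generated. Pull the above classes back to the preimage of $R\cap\Gamma_m$, where they are still atoroidal. By the five-term exact sequence, the dimension drops by at most $\dim H^1(K;\Q)$, which does not depend on $m$.

\par\medskip
\textbf{Genus at least three.} By \cite[Theorem 2.2]{AC}, the Hodge class and the Euler class of a puncture are linearly independent in $H^2(\PMod(S);\Q)$. The first is bounded, being pulled back from the Maslov class of the symplectic group, and the second is bounded by Remark~\ref{rem:fdtc}. Hence both are atoroidal.
\end{proof}

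\begin{cor}\label{cor:boundary}
Let $\Sigma$ have genus $g$, $n$ punctures, and $k\ge1$ boundary components, with $3g-3+n+k\ge2$. The finitely generated groups quasi-isometric to $\Mod(\Sigma)$ form infinitely many virtual isomorphism classes.
\end{cor}
\begin{proof}
By Remark~\ref{rem:fdtc}, $\Mod(\Sigma)$ is quasi-isometric to $\Z^k\times\Mod(S)$ for $S=S_{g,n+k}$, where we replace $S_{1,2}$ by $S_{0,5}$ if needed. By Proposition~\ref{prop:dimension}, $\HH(S)$ contains infinitely many lines. Each has a finite $G$-orbit, so we conclude by Theorems~\ref{thm:structure} and~\ref{thm:classification}.
\end{proof}

For braid groups we can also remove the finite kernels.

\begin{cor}\label{cor:braids}
Let $n\ge4$. A finitely generated group is quasi-isometric to $B_n$ if and only if it is commensurable with an atoroidal $\Z$-central extension of a finite-index subgroup of $\Mod(S_{0,n+1})$. These groups are residually finite and virtually poly-free, and they form infinitely many commensurability classes.
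\end{cor}
\begin{proof}
Let $\Lambda$ be quasi-isometric to $B_n$, and let $\Lambda_0$, $T$, and $\Gamma$ be as in Theorem~\ref{thm:structure}. We can assume that $\Gamma\le\PMod(S_{0,n+1})$. By the Birman exact sequence, $\Lambda_0/T$ is then an iterated extension of finitely generated free groups. Such a group is residually finite and good in the sense of Serre, so each of its extensions with finite kernel is residually finite (see \cite[Section I.2.6]{Ser} and \cite{GJZ}).

Hence $\Lambda_0$ is residually finite, and it has a finite-index subgroup which meets $T$ trivially. This subgroup embeds in $\Lambda_0/T$ with finite index, so $\Lambda$ is commensurable with $\Lambda_0/T$. The converse follows from Theorem~\ref{thm:structure}, and the last assertion from Corollary~\ref{cor:boundary}.
\end{proof}

\end{document}
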